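\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\an}{\mathrm{an}}

\begin{document}

\title{Lie Groups of Automorphisms of $p$-adic Uniformizing Spaces}
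\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Galois topological covering of the Berkovich space of a smooth projective $p$-adic variety $M$ with ample canonical bundle. We show that $\Aut(X)$ is locally compact, and we describe its closed $p$-adic Lie subgroups which contain the deck group. The Lie algebra of such a group is a sum of special linear algebras, $X$ maps onto the corresponding product of Drinfeld spaces, and a finite covering of $M$ splits accordingly. This is an analogue of the theorem of Nadel and Frankel. It always applies to the closure of the commensurator of the deck group.
\end{abstract}
\maketitle
\sloppy

\section{Introduction}

Kazhdan conjectured that an irreducible bounded domain with a compact quotient and a one-parameter group of automorphisms is symmetric. Nadel and Frankel (\cite{nad}, \cite{fra}) proved a stronger statement: every complex projective manifold with ample canonical bundle has a finite covering $M_1\times M_2$, where the universal covering of $M_1$ is a bounded symmetric domain and that of $M_2$ has a discrete automorphism group. Over a $p$-adic field, the Drinfeld spaces, their products and their finite coverings uniformize projective varieties and have large groups of automorphisms (\cite{dri}, \cite{rz}, \cite{var}). We show here that they account for every Lie group of symmetries of a $p$-adic uniformization of a canonically polarized variety.

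Let $K$ be a finite extension of $\Q_p$ inside $C=\CC_p$. Let $M$ be a smooth projective variety over $K$ with ample canonical bundle, and let $\pi:X\to M^{\an}$ be a Galois topological covering of its Berkovich space, with group $\Gamma$. We assume that $X$ is geometrically connected, and we call it a \emph{uniformizing space}. The group $\Aut(X)$ of $K$-analytic automorphisms is given the topology of uniform convergence on compact sets. For a finite extension $k\subset K$ of $\Q_p$, we write $\Omega^d_k$ for the complement of the $k$-rational hyperplanes in $(\PR^d_K)^{\an}$.

\begin{theorem}\label{T}
The group $\Aut(X)$ is locally compact, it acts properly on $X$, and $\Gamma$ is a cocompact lattice in it. Let $G$ be a closed subgroup which contains $\Gamma$ and is a $p$-adic Lie group. Let $\g$ be its Lie algebra and $\Lambda$ the kernel of its adjoint representation. Then, after a finite extension of $K$, there are integers $r\geq0$ and $d_1,\dots,d_r\geq 1$, and finite extensions $k_1,\dots,k_r\subset K$ of $\Q_p$, with the following properties.
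\begin{enumerate}
\item $\g\cong\bigoplus_i\mathfrak{sl}_{d_i+1}(k_i)$. The group $\Lambda$ is discrete, and $G/\Lambda$ contains $H=\prod_i PSL_{d_i+1}(k_i)$ with finite index.
\item There is a smooth surjective $\Ad^{-1}(H)$-equivariant morphism
$$f:X\to\prod_{i=1}^r\Omega_{k_i}^{d_i},$$
and the induced morphism from $\Lambda\backslash X$ is proper.
\item $M_C$ has a finite \'etale covering $M_1\times M_2$, where the tangent bundle of $M_1$ is the subbundle spanned by the vector fields of $\g$, and the tangent bundle of $M_2$ is $\ker df$. In particular $\dim M_1=\sum_i d_i$.
\end{enumerate}
\end{theorem}

The automorphism group of a Drinfeld space was determined by Berkovich \cite{ber1} and by Ishida and Kato \cite{ik}, and that of a product of Drinfeld spaces by Alon \cite{alon}, who points out that no other $p$-adic symmetric spaces are known. Theorem \ref{T} goes in the opposite direction, from the group to the space. It is not assumed that $G$ is semisimple or linear, that $X$ is Stein or lies in a flag variety, or that $M$ has any particular kind of reduction. The algebraicity of $M$ is used throughout; for analytic spaces attached to other simple groups see van der Put and Voskuil \cite{pv}. For Shimura varieties uniformized by Rapoport--Zink spaces, a restriction to the Drinfeld type comes from Kottwitz's work on isocrystals, see \cite{kr}.

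One part of the complex picture is missing. We do not prove that $\Aut(X)$ itself is always a $p$-adic Lie group, which would be the analogue of H.~Cartan's theorem on bounded domains.

Here is an outline of the proof. Local compactness comes from an intrinsic norm on pluricanonical forms. The same norm shows that the quotient of $X$ by any other cocompact lattice is projective, so we are free to change the lattice. The algebra $\g$ defines an algebraic flat bundle on $M$, which we study over the complex numbers. We find that $\g$ is semisimple and that its isotropy algebras are parabolic. This gives a morphism $f$ from $X$ to a flag variety $Z$. The dynamics of $G$ on $Z$ produces a fibre component which is compact modulo $\Lambda$, and a change of lattice turns it into the splitting of $M$.

We are then reduced to a simple group and an \'etale $f$, and two points remain. The first is that the image of $f$ avoids the closed orbits of the rational parabolic subgroups. Here we average a Lefschetz formula over the compact open subgroups of a solvable group acting on a curve. The second is that $\dim Z$ is at most the dimension of the Bruhat--Tits building. Here we pass to an arithmetic lattice, and compare the growth of Betti numbers on the $p$-adic and complex sides. Only projective space satisfies this inequality.

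The uniformizations of Shimura varieties carry Hecke correspondences. In the presence of such correspondences no Lie hypothesis is needed:

\begin{theorem}\label{R}
The closure of the commensurator of $\Gamma$ in $\Aut(X)$ is a $p$-adic Lie group. If $\Gamma$ has infinite index in its commensurator, then the conclusions of theorem \ref{T} hold for this group with $r\geq1$. In particular, $X$ then maps onto a Drinfeld space.
\end{theorem}

\section{The automorphism group as a locally compact group}\label{sec:aut}

We enlarge $K$ by finite extensions whenever it is convenient. We fix an isomorphism of fields $C\cong\CC$, so that every variety over $C$ has an associated complex space. We use GAGA on both sides without comment. We write $\omega$ for the canonical bundle and $\varpi$ for a uniformizer of $K$. Boundedness of tensors on $X$ refers to metrics pulled back from $M^{\an}$.

Cover $M^{\an}$ by finitely many strictly affinoid domains over which $\pi$ splits. By Raynaud's theory there is a normal projective model of $M$, with formal completion $\fM$, such that these domains come from open subsets of $\fM$. We may take it to carry a very ample line bundle $\cL$ extending some $\omega^m$. By normality, an open subset of $\fM$ and its generic fibre have the same connected components. Hence $X$ is the generic fibre of a Zariski $\Gamma$-torsor $\fX\to\fM$. We give $\omega^m$ the metric defined by $\cL$.

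Two morphisms to $X$ are \emph{congruent modulo $\varpi^k$} on a set $D$ if, for every non-Archimedean field $L/K$, they take each $L$-point of $D$ to congruent points of $\fX(O_L)$. These congruences, for compact $D$, define the topology of $\Aut(X)$. Composition is continuous because a morphism is Lipschitz on compact sets.

Since $X$ has no boundary, each point has affinoid neighbourhoods $A\subset A'$ for which restriction from $A'$ to $A$ is completely continuous. As $K$ is locally compact, Montel's theorem follows: a sequence of sections of a vector bundle which is bounded on each compact set has a convergent subsequence.

The next lemma rests on the idea of Temkin's K\"ahler seminorm \cite{tem}.

\begin{lemma}\label{jac}
There is a constant $c$ such that
$$c^{-1}|s|(gx)\leq|g^*s|(x)\leq c|s|(gx)$$
for all $g\in\Aut(X)$, all $x\in X$ and all local sections $s$ of $\omega^m$.
\end{lemma}

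\begin{proof}
Let $n=\dim X$. Consider at a point $x$ the $m$-fold products of forms $dh_1\wedge\dots\wedge dh_n$, where $h_i\in O_{X,x}$ and $|h_i(x)|\leq1$. Call a global section of $\omega^m$ \emph{integral} if its value at every $x$ lies in the span of these products over the valuation ring of $\mathcal H(x)$. Automorphisms preserve integrality. By the compactness of $M^{\an}$, every section of small enough supremum norm is integral.

Conversely, integral sections are uniformly bounded. Indeed, $X$ is covered by the $\Gamma$-translates of finitely many affinoids $A$ with trivial tangent bundle, and a function on $A$ attains its maximum on the finite Shilov boundary. Let $x$ be a point of this boundary. By Noether normalization, $\mathcal H(x)$ is a finite extension of the completion of $K(t_1,\dots,t_n)$ for the Gauss norm. The derivations $\partial/\partial t_i$ are bounded on the latter field, hence on $\mathcal H(x)$. So the forms above are bounded at $x$.

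Let $s_0,\dots,s_N$ be a basis of $H^0(\fM,\cL)$, so that $\max_i|s_i|=1$ everywhere. It follows that the sections $g^*s_i$ are bounded independently of $g$. This is the second inequality. Applying it to $g^{-1}$ gives the first.
\end{proof}

\begin{prop}\label{lc}
$\Aut(X)$ is a locally compact group which acts properly on $X$, and $\Gamma$ is a cocompact lattice in it.
\end{prop}

\begin{proof}
Let $D_0$ be compact and suppose that $g_jD_0\cap D_0\neq\emptyset$ for all $j$. The morphism $\pi g_j$ has projective coordinates $g_j^*s_i$, and $c^{-1}\leq\max_i|g_j^*s_i|\leq c$. By Montel's theorem we may assume that $\pi g_j$ converges.

Let $D\supset D_0$ be the generic fibre of a connected quasi-compact open subset of $\fX$. Fix $k$ so large that $\pi g_j\equiv\pi g_k$ modulo $\varpi$ on $D$ for all $j\geq k$. For $x\in D$ there is a unique $\gamma_j(x)\in\Gamma$ such that $g_jx$ and $\gamma_j(x)g_kx$ have the same reduction. The level sets of $\gamma_j$ are compact and finite in number, so $\gamma_j$ is constant. As $g_jD$ meets $D_0$, only finitely many constants occur. Along a subsequence the $g_j$ therefore have the same reduction on $D$. They then converge on $D$, since $\fX\to\fM$ is a local isomorphism.

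A diagonal argument, applied also to the inverses, gives a subsequence along which $g_j$ and $g_j^{-1}$ converge to morphisms $X\to X$. The two limits are inverse to each other. Hence inversion is continuous, and $\{g:gD_0\cap D_0\neq\emptyset\}$ is compact. If $\Gamma D_0=X$, this set meets every coset $\Gamma g$.
\end{proof}

We recall how vector fields arise (see \cite{poo} and \cite{ard}, \S3.2). Let $\operatorname{Spf}A\subset\fX$ be open and nonempty. The automorphisms congruent to the identity modulo $p^2$ on its generic fibre form a compact open subgroup $U$. For $g\in U$, the series $\log g^*$ converges to an element of $p^2\operatorname{Der}(A)$, whose exponential is $g^*$. If $G\subset\Aut(X)$ is a closed $p$-adic Lie subgroup, these logarithms identify $\g$ with a Lie algebra of vector fields on $X$, compatibly with the action of $G$. On a given compact set, $\exp\xi$ acts as the time one flow of $\xi$ for all small $\xi\in\g$.

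\begin{lemma}\label{lie}
Let $G\subset\Aut(X)$ be a closed subgroup. If the logarithms of the elements of $G\cap U$ lie in a Lie algebra $\mathfrak s\subset\operatorname{Der}(A)[1/p]$ of finite dimension over $K$, then $G$ is a $p$-adic Lie group.
\end{lemma}

\begin{proof}
By the Campbell--Hausdorff formula, $\exp(\mathfrak s\cap p^2\operatorname{Der}(A))$ is a $p$-adic Lie group. The compact group $G\cap U$ maps to it continuously, and injectively by the identity theorem.
\end{proof}

By the theorem of Aubin and Yau, $M(\CC)$ has a K\"ahler--Einstein metric. Hence $T_M$ is semistable of negative slope with respect to $\omega$.

\begin{lemma}\label{bounded}
Every bounded vector field $\xi$ on $X$ is zero.
\end{lemma}

\begin{proof}
Let $E\subset M$ be a general pluricanonical complete intersection curve of high degree, over a finite extension of $K$. By \cite{mr}, $\Omega^1_M|_E$ is semistable of positive degree, so it is ample \cite{har}. Let $E'$ be a component of $\pi^{-1}(E)$.

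A bounded function $h$ on $E'$ is constant. Indeed, $E'$ is covered by translates of finitely many affinoids, so the nonzero suprema of $|h|$ on them lie in a discrete subgroup of $\mathbb R_{>0}$. Hence $|h|$ attains its maximum. But a nonconstant function on $E'$ is an open map to the affine line.

Fix a closed point $e\in E$. For large $k$, the bundle $(\operatorname{Sym}^k\Omega^1_M|_E)(-e)$ is generated by its sections. Evaluating them on $\xi$ gives bounded functions on $E'$ which vanish over $e$, hence everywhere. So $\xi$ vanishes on $E'$. Since the curves $E$ cover a dense open subset of $M$, we get $\xi=0$.
\end{proof}

\section{Quotients by other lattices}

Let $\Gamma'$ be a cocompact lattice in $\Aut(X)$, possibly with torsion. Every point of $X$ has an affinoid neighbourhood which is stable under its finite stabilizer and disjoint from its other translates. So $\Gamma'\backslash X$ is a normal proper analytic space, and a power of $\omega$ descends to it. We adapt the classical method of Poincar\'e series.

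\begin{prop}\label{proj}
$\Gamma'\backslash X$ is a projective variety, and the descended line bundle is ample.
\end{prop}

\begin{proof}
Call a section of a power of $\omega^m$ on $X$ \emph{decaying} if its norm tends to $0$ at infinity. We first construct such sections. Let $F$ be the Zariski local system on the special fibre $\fM_s$ with stalk $(O_K/\varpi)[\Gamma]$ defined by $\fX$. The sections of $\cL^k\otimes F$ are the sections of $\cL^k$ on $\fX_s$ with quasi-compact support. Filter $O_{\fM_s}$ by coherent subsheaves so that each quotient is supported on one irreducible component. On such a component $F$ is constant, so Serre's vanishing theorem gives $H^1(\fM_s,\cL^k\otimes F)=0$ for large $k$. Lifting modulo successive powers of $\varpi$, we see that every section of $\cL^k\otimes F$ lifts to a decaying section.

Let $x\in X(C)$. Choose a section $u$ of a power of $\cL$ on $\fM_s$ such that $\{u\neq0\}$ contains the reduction of $\pi(x)$, and $\fX$ splits over it. The characteristic function of the sheet through $x$, multiplied by a high power of $u$, extends to a section of $\cL^k\otimes F$. Its lift $s$ satisfies $|s|(x)=1>|s|(\gamma x)$ for $1\neq\gamma\in\Gamma$. Using these sections and those coming from $M$, and taking products and $C$-linear combinations, we obtain decaying sections which are nonzero at $x$ and vanish on any given finite set of other points.

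Now let $x,y\in X(C)$ lie in different $\Gamma'$-orbits, and trivialize the fibres of $\omega$ at $x$ and $y$. Take a decaying $s$ with $s(x)\neq0$. By lemma \ref{jac}, only finitely many $\gamma\in\Gamma'$ satisfy $|\gamma^*s(x)|\geq|s(x)|$ or $|\gamma^*s(y)|\geq|s(x)|$. Take a decaying $t$ with $t(x)\neq0$ which vanishes at the corresponding points $\gamma x\neq x$ and $\gamma y$. Let $a,b$ be positive multiples of the order of the stabilizer of $x$. The series
$$\theta=\sum_{\gamma\in\Gamma'}\gamma^*(t^as^b)$$
converges, and $|\theta(y)|<|\theta(x)|$ for fixed $a$ and large $b$. We can do the same with $x$ and $y$ exchanged. Thus the invariant sections have no common zero and separate the orbits. By the Noetherian property, finitely many of them, of the same degree, define an injective morphism from $\Gamma'\backslash X$ to a projective space. This morphism is finite, and the proposition follows.
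\end{proof}

\section{The Lie algebra and the map to a flag variety}\label{sec:flag}

We begin with a statement in complex geometry. It differs from Nadel's semisimplicity theorem in that the vector fields need not be complete. The integration by parts below is of the kind used in \cite{dem}, and the parabolic subalgebra is the one attached to the Harder--Narasimhan filtration in \cite{ab}.

\begin{prop}\label{complex}
Let $\h$ be a finite dimensional complex Lie algebra of holomorphic vector fields on the universal covering of $M(\CC)$, stable under the fundamental group. Then $\h$ is semisimple, and the subalgebras $\q_x=\{\xi\in\h:\xi(x)=0\}$ are parabolic and have the same dimension.
\end{prop}

\begin{proof}
Suppose that $\h$ is not semisimple. The last nonzero derived algebra of its radical contains an irreducible representation $\fa$ of the fundamental group, which consists of commuting vector fields. We view $\fa$ as a flat bundle with a map to $T_M$, of generic rank $s\geq1$. The $s$-th exterior power of this map is a section
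$$u\in H^0(M,\Omega^{n-s}\otimes\omega^{-1}\otimes\textstyle\bigwedge^s\fa^*),\qquad n=\dim M.$$
Give $\omega$ a metric whose curvature is a K\"ahler form $\eta$. Give $\fa$ a harmonic metric \cite{cor}, which is pluriharmonic. For a flat section $v\neq0$ of $\bigwedge^s\fa^*$, the function $\log|v|$ is plurisubharmonic, being a convex function on the space of metrics composed with a pluriharmonic map. Let $\Phi$ be the smooth semipositive $(n-s,n-s)$-form obtained by pairing $u$ with $\bar u$.

Near a general point, choose coordinates $(z,w)$ in which the orbits of $\fa$ are the sets $w=\text{const}$. As $\fa$ is commutative, the kernel of $\fa\to T_M$ is constant along the orbits. Therefore
$$u=dw_1\wedge\dots\wedge dw_{n-s}\otimes\kappa\otimes v(w),$$
where $\kappa$ is a holomorphic frame of $\omega^{-1}$. So $\Phi$ is $|\kappa|^2|v(w)|^2$ times the volume form in $w$. The logarithm of this coefficient is strictly plurisubharmonic in $z$. Hence $i\partial\bar\partial\Phi\wedge\eta^{s-1}$ is positive on a dense open set, contrary to Stokes' theorem. Thus $\h$ is semisimple.

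Let $F^a$ be the part of slopes $\geq a$ in the Harder--Narasimhan filtration of the holomorphic bundle $\h$. Tensor products of semistable sheaves are semistable, so $[F^a,F^b]\subset F^{a+b}$. At a general point, $F^{>0}$ is therefore a subalgebra of nilpotent elements, and it lies in the nilradical of a Borel subalgebra. Its orthogonal for the Killing form is $F^0$, which thus contains this Borel subalgebra. The map $F^0\to T_M$ is zero, since $T_M$ is semistable of negative slope. So $\q_x$ contains a Borel subalgebra for general $x$, and by passing to the limit, for all $x$.

Finally, let $y_j\to x$, where the $\q_{y_j}$ have the minimal dimension. We may assume that they converge in a flag variety to some $\q\subset\q_x$. Moving $y_j$ by the flows of small elements of $\h$, we may assume that $\q_{y_j}=\q$. If $\q\neq\q_x$, there is an $\mathfrak{sl}_2$-triple $(e_+,h,e_-)$ in $\q_x$ with $e_+,h\in\q$ and $e_-\notin\q$. A holomorphic action of $\mathfrak{sl}_2$ is linearizable near a fixed point \cite{gs}, and in a linear representation a vector killed by $e_+$ and $h$ is killed by $e_-$. So $e_-(y_j)=0$ for large $j$, a contradiction.
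\end{proof}

Let $G$ be as in theorem \ref{T}, and let $\h$ be the $K$-span of $\g$ in the vector fields on $X$. The quotient of $X\times\h$ by $\Gamma$ is an algebraic flat bundle of Lie algebras on $M$, with a map $a$ to $T_M$. This map satisfies
$$[a\xi,a\xi']=a([\xi,\xi']+\nabla_{a\xi}\xi'-\nabla_{a\xi'}\xi),$$
and it kills no nonzero flat subbundle. These properties are algebraic, so over $\CC$ the flat sections form a Lie algebra as in proposition \ref{complex}. The conclusions of the proposition are algebraic too, and so they hold on $X$.

The radical of $\g$ spans a solvable ideal of $\h$. Hence $\g$ is semisimple, and $\Ad:G\to\Aut(\g)$ is open with discrete kernel $\Lambda$. Write $\g=\bigoplus_i\g_i$ as a sum of simple ideals. We use the following notation.
\begin{itemize}
\item $\bH=\prod_i\bH_i$ is the adjoint group of $\g$ over $\Q_p$.
\item $H_i$ is the subgroup of $\bH_i(\Q_p)$ generated by its unipotent elements, and $H=\prod_iH_i$.
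\item $f:X\to Z^{\an}$ is the morphism $x\mapsto\q_x$, where $Z$ is a flag variety of $\h$. Since $\h$ is a quotient of $\g\otimes K$, it is a flag variety of $\bH_K$, and $Z=\prod_iZ_i$. Each $Z_i$ has positive dimension, because $\g_i$ consists of vector fields which are not all zero.
\item $\F\subset T_X$ is the subbundle spanned by $\h$, and $\cK=\ker df$.
\end{itemize}
The map $f$ is equivariant, and a parabolic subalgebra is its own normalizer. So $df$ maps $\F$ isomorphically onto $f^*T_Z$. Thus $f$ is smooth and $T_X=\F\oplus\cK$. Both summands are integrable and descend to $M$.

\begin{lemma}\label{image}
Each $\bH_i$ is isotropic, and $\Ad(G)$ contains $H$ with finite index.
\end{lemma}

\begin{proof}
Passing to subgroups of finite index, we may assume that $\Ad(G)\subset\bH(\Q_p)$. The projection of $\Ad(\Gamma)$ to $\bH_i(\Q_p)$ is unbounded, since otherwise $\g_i$ would consist of bounded vector fields, contrary to lemma \ref{bounded}. So $\bH_i$ is isotropic. Then $H_i$ is simple and has finite index in $\bH_i(\Q_p)$, and every unbounded open subgroup contains it \cite{pra}. Hence the projection of $\Ad(G)$ contains $H_i$. The open subgroup $\Ad(G)\cap H_i$ of $H_i$ is therefore normal, and so equals $H_i$.
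\end{proof}

From now on we replace $G$ by $\Ad^{-1}(H)$, and $\Gamma$ by its intersection with this group.

\section{The splitting of $M$}

In this section $X$, $M$ and $Z$ are taken over $C$, unless stated otherwise. The action of $G$ is still proper and cocompact. For a parabolic $\Q_p$-subgroup $P$ of $\bH$, we let $\n_P\subset\g$ be the Lie algebra of its unipotent radical, and $Z_P$ the closed orbit of $P_C$ in $Z$. This orbit is the fixed locus of the unipotent radical, and the whole radical of $P$ acts trivially on it. A Berkovich point of $Z_P$ is called \emph{generic} if it lies over the generic point of the scheme $Z_P$. Generic points are dense.

\begin{lemma}\label{contract}
Let $Y\subset X$ be a nonempty connected smooth closed subspace, stable under $g\in G$. If $\xi\in\g$ vanishes on $Y$ and $\Ad(g)^j\xi\to0$, then $\xi=0$.
\end{lemma}

\begin{proof}
The operator $\ad\xi$ is nilpotent. Given $t\in\Q_p$, take $j$ so large that $\exp(t\Ad(g)^j\xi)$ is defined and acts as a flow near some point of $Y$. It fixes $Y$ pointwise near that point, hence everywhere. So does its conjugate $u_t=g^{-j}\exp(t\Ad(g)^j\xi)g^j$. By properness the $u_t$ lie in a compact set. Since $\Ad(u_t)=\exp(t\ad\xi)$, we get $\xi=0$.
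\end{proof}

\begin{lemma}\label{stab}
Let $R$ be a closed subgroup of $P(\Q_p)\cap H$ which projects trivially to every $\bH_i$ contained in $P$. Let $S\subset Z$ be a smooth $R$-stable closed subvariety such that $\Ad^{-1}(R)$ acts cocompactly on $f^{-1}(S)$. Let $Y$ be a component of $f^{-1}(S)$, with stabilizer $J$ in $\Ad^{-1}(R)$. Then one of the following holds:
\begin{enumerate}
\item $J\cap\Lambda$ acts cocompactly on $Y$.
\item There are $g\in J$ and $\xi\in\n_P$ such that $\Ad(g)^j\xi\to0$ and $\xi|_Y\neq0$.
\end{enumerate}
If $S\subset Z_P$, then (1) holds.
\end{lemma}

\begin{proof}
The components of $f^{-1}(S)$ form a locally finite family, so $J$ is open in $\Ad^{-1}(R)$ and acts cocompactly on $Y$. As $Y$ is connected, $J$ is compactly generated. If $\Ad(J)$ is bounded, then $J/(J\cap\Lambda)$ is compact, and (1) holds.

A compactly generated subgroup of $GL_N(\Q_p)$ whose elements have only eigenvalues of absolute value $1$ is bounded \cite{par}. So if $\Ad(J)$ is unbounded, some $g\in J$ has an eigenvalue of absolute value $\neq1$ on a factor $\g_i$ with $\bH_i\not\subset P$. The semisimple part of $\Ad(g)$ lies in a Levi subgroup of $P$, and $\g_i$ is generated by $\n_P\cap\g_i$ and the opposite nilradical, which is dual to it. Hence $g$ has such an eigenvalue on $\n_P$. Then $g$ or $g^{-1}$ contracts a nonzero $\xi\in\n_P$, and lemma \ref{contract} gives (2). If $S\subset Z_P$, then $\n_P$ vanishes on $Y$, which excludes (2).
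\end{proof}

\begin{lemma}\label{generic}
Suppose that $f(X)$ meets no $Z_{P'}$ with $P'\subsetneq P$. Let $R$ be the intersection of $H$ with the radical of $P$. Then every generic point $z$ of $Z_P$ has a neighbourhood $O$ in $Z_P$ such that $f^{-1}(O)\subset\Ad^{-1}(R)D$ for some compact set $D$.
\end{lemma}

\begin{proof}
The group $\Ad^{-1}(P)$ is cocompact in $G$, so $f^{-1}(Z_P)=\Ad^{-1}(P)D_0$ with $D_0$ compact. Let $L$ be the quotient of $P$ by its radical. The space $Z_P^{\an}$ is metrizable. So if the lemma fails, there are $x_j\in f^{-1}(Z_P)$ and $g_j\in\Ad^{-1}(P)$ such that $f(x_j)\to z$, $g_jx_j\in D_0$, and the image of $g_j$ in $L(\Q_p)$ tends to infinity.

Write the Cartan decomposition of this image as $c_ja_jc_j'$. We may assume that $c_j\to c$ and $c'_j\to c'$, that $a_j$ is a dominant element of a maximal split torus, and that $|\beta(a_j)|\to\infty$ for some simple relative root $\beta$. Let $P'\subsetneq P$ be the preimage of the maximal parabolic subgroup of $L$ defined by $\beta$.

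Embed $Z_P$ in $\PR(V)$ as the orbit of a highest weight line, and let $v^*$ be the highest weight coordinate. Let $V_0\subset V$ be the subspace fixed by the unipotent radical of $P'$. On each weight space outside $V_0$, the eigenvalue of $a_j$ is at most $|\beta(a_j)|^{-1}$ times the highest one in absolute value. Since $z$ is generic, $v^*(c'z)\neq0$. So every limit point of $f(g_jx_j)$ lies in $c(Z_P\cap\PR(V_0))=cZ_{P'}$. It also lies in $f(D_0)$, contrary to the assumption for the parabolic subgroup $cP'c^{-1}$.
\end{proof}

By \cite{bh}, each $H_i$ contains a torsion free cocompact arithmetic lattice. Its commensurator is dense in $H_i$, by weak approximation.

\begin{prop}\label{split}
$M$ has a finite \'etale covering $M_1\times M_2$ on which $\F=T_{M_1}$ and $\cK=T_{M_2}$.
\end{prop}

\begin{proof}
\emph{A compact fibre.} Choose $P$ minimal such that $f(X)$ meets $Z_P$; possibly $P=\bH$. The intersection is open in $Z_P$. By lemma \ref{generic} it contains a $C$-point $z$ such that $\Ad^{-1}(R)$ acts cocompactly on $f^{-1}(z)$. Let $Y$ be a component of this fibre, and $\Lambda_Y$ its stabilizer in $\Lambda$. By lemma \ref{stab}, $Y_0=\Lambda_Y\backslash Y$ is compact.

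The vector fields of $\h$ are $\Lambda$-invariant. So the flows of the small ones are defined along all of $Y$. Let $B$ be a small open polydisc in a complement of the isotropy algebra of $z$. The map $(b,y)\mapsto\exp(b)y$ is a $\Lambda_Y$-equivariant open immersion $B\times Y\to X$. It takes each $B\times\{y\}$ into a leaf of $\F$, and each $\{b\}\times Y$ onto a component $Y_b$ of a fibre of $f$.

\emph{Changing the lattice.} Let $\Delta\subset H$ be a torsion free cocompact lattice, $\Gamma'=\Ad^{-1}(\Delta)$ and $M'=\Gamma'\backslash X$. Let $E$ be the branch divisor of $X\to M'$, with the usual coefficients $1-1/e$. By proposition \ref{proj}, $M'$ is projective and $K_{M'}+E$ is ample. Since $Y_b$ is compact modulo $\Lambda$, its stabilizer in $\Gamma'$ has finite, hence trivial, image in $\Delta$. So this stabilizer is $\Lambda_Y$. We obtain a family of embeddings $j_b:Y_0\to M'$, and the divisor $E_0=j_b^*E$ does not depend on $b$. The pair $(Y_0,E_0)$ has quotient singularities, and $K_{Y_0}+E_0$ is ample because $\omega_X|_Y\cong\omega_Y$ equivariantly. The automorphism group $A$ of such a pair is finite (see \cite{kp}).

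Let $T$ be the Zariski closure of the points $[j_b(Y_0)]$ in the Hilbert scheme of $M'$. The general member of $T$ is integral, is tangent to $\cK$, and has dimension equal to the rank of $\cK$. So it is the closure of a leaf, and a general point of $M'$ lies on exactly one such member. This defines a rational map $M'\dashrightarrow T$. The members which, together with the restriction of $E$, are isomorphic to $(Y_0,E_0)$ form a dense constructible subset of $T$. These isomorphisms are unique up to $A$, so they combine to a rational map $\psi:M'\dashrightarrow Y_0/A$. On $B\times Y_0$ it is the projection. Hence $\ker d\psi=\F$ at the general point.

The rational functions on $Y_0/A$ pull back to meromorphic functions on $X$ which are killed by $\g$. By the identity theorem, the subgroup of $G$ fixing all of them is open. It contains the cocompact group $\Gamma'$, so it has finite index. Therefore, after replacing $M$ by a finite covering, $\psi$ is also a rational map on $M$. The general leaf of the regular foliation $\F$ on $M(\CC)$ is then compact.

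\emph{The product.} By \cite{bea}, Theorem A, the decomposition $\F\oplus\cK$ of the tangent bundle of the K\"ahler--Einstein manifold $M(\CC)$ comes from a decomposition $U_1\times U_2$ of its universal covering, on which the fundamental group $\Pi$ acts diagonally. Let $\Pi_1$ be the kernel of the action on $U_2$, and $\Pi_2$ the kernel of the action on $U_1$. The stabilizer of a very general point of $U_2$ is $\Pi_1$. So $M_1=\Pi_1\backslash U_1$ is a compact leaf with trivial normal bundle. Its canonical bundle is ample, and so $\Aut(M_1)$ is finite. The kernel of $\Pi\to\Aut(M_1)$ is $\Pi_1\times\Pi_2$, and it defines the required covering.
\end{proof}

\begin{lemma}\label{reduce}
Let $x\in X(\bar K)$. After a finite extension of $K$, there is a geometrically connected smooth $K$-analytic space $\Sigma$ with a proper cocompact action of $H$, and an equivariant \'etale morphism $\Sigma\to Z^{\an}$ whose image contains $f(x)$. For every torsion free cocompact lattice $\Delta\subset H$, it is a uniformizing space with deck group $\Delta$. The same holds for $H_i$, $Z_i$ and the $i$-th coordinate of $f(x)$.
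\end{lemma}

\begin{proof}
By proposition \ref{split}, the leaf of $\F$ through $\pi(x)$ is a smooth projective variety with ample canonical bundle. We may assume that it is defined over $K$, and that $x$ is a $K$-point. The component $X_1$ of its preimage through $x$ is a uniformizing space, and $f|_{X_1}$ is \'etale. The stabilizer $G_1$ of $X_1$ is open in $G$, since $\g$ is tangent to $X_1$. Its image in $\Aut(X_1)$ is a closed subgroup with Lie algebra $\g$, so $\Ad(G_1)=H$ by lemma \ref{image}.

An element of $\Lambda\cap G_1$ preserves $f$. So if it fixes a geometric point of $X_1$, it acts trivially on $X_1$. Hence $\Sigma=(\Lambda\cap G_1)\backslash X_1$ is \'etale over $Z^{\an}$. The group $\Delta$ acts freely on its underlying topological space. By proposition \ref{proj} for $X_1$, the quotient is projective with ample canonical bundle.

For the last statement, choose torsion free cocompact lattices $\Delta_j\subset H_j$. Apply what we have proved to $\Sigma$, with the group $H_i\times\prod_{j\neq i}\Delta_j$ in place of $G$.
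\end{proof}

\section{A fixed point formula on curves}

We now average a Lefschetz formula over a group. Local terms of the kind used here were introduced by Huber \cite{hub}. As before, continuity of an action refers to uniform convergence on compact sets.

\begin{prop}\label{curve}
Let $Y$ be a connected separated smooth $C$-analytic curve without boundary, and $z:Y\to(\PR^1)^{\an}$ an \'etale morphism. Let $J$ be a $p$-adic Lie group acting continuously, properly and cocompactly on $Y$, so that $g^*z=\alpha(g)z+\beta(g)$ with $\alpha(g),\beta(g)\in C$. Assume that $|\alpha|$ is not identically $1$, and that the kernel of the action is not open. Then $z$ has no poles.
\end{prop}

\begin{proof}
Dividing by the kernel, we may assume that $J$ acts faithfully and is not discrete. The stabilizer $J_x$ of a point $x$ of type $2$ is compact and open. It acts on the smooth projective residue curve $C_x$ through a finite group. The closed points $e\in C_x$ are the directions at $x$. For $0\neq h\in\mathcal H(x)$, let $\ord_e h$ be the order at $e$ of the reduction of $h/c$, where $c\in C$ and $|c|=|h|$.

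\emph{Local terms.} Let $g\neq1$ fix $x$ and $e$. Choose a function $t$ near $x$ whose reduction is a local parameter at $e$, and put
$$i_e(g)=\ord_e(g^*t-t).$$
Here $g^*t\neq t$, because $t$ is a coordinate on an annulus in the direction $e$. If $g\in J_x$ moves $e$, put $i_e(g)=0$. We claim that
\begin{equation}\label{vertex}
\sum_{e\in C_x}i_e(g)=2-\operatorname{tr}(g\mid H^1(C_x,\Q_\ell)),\qquad 1\neq g\in J_x,
\end{equation}
where $\ell\neq p$. If $g$ acts nontrivially on $C_x$, this is the Lefschetz formula. Suppose that it acts trivially, and let $u$ be another function near $x$. Expanding $u$ in the coordinate $t$ on a general residue disc, we find that at $x$
\begin{equation}\label{taylor}
\Big|\frac{g^*u-u}{g^*t-t}-\frac{du}{dt}\Big|\leq|u|\,|g^*t-t|.
\end{equation}
Choose $c$ with $|c|=|g^*t-t|<1$. By (\ref{taylor}), the operator $(g^*-1)/c$ reduces to a nonzero rational vector field on $C_x$. Its order at each $e$ is $i_e(g)$, and (\ref{vertex}) is the formula for its degree.

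The function $i_e$ is bounded on $J_e\setminus\{1\}$, where $J_e$ is the stabilizer of $e$. Indeed, it is locally constant. For $g$ near $1$, (\ref{taylor}) with $u=z$ gives
$$i_e(g)=\ord_e((\alpha(g)-1)z+\beta(g))-\ord_e(dz/dt),$$
and $\ord_e$ takes at most two values on the span of $1$ and $z$.

The integer $i_e(g)$ is the dominant degree of $g^*t-t$ near the end $e$. It can be computed in any coordinate on a disc or an annulus with this end, oriented like $t$, since the divided difference of two such coordinates has constant absolute value. Write $N_A(g)$ for the number of $C$-points of $A$ fixed by $g$, with multiplicities. If $g$ preserves an open disc $A$ with end $e$, the Newton polygon gives
\begin{equation}\label{disc}
i_e(g)=N_A(g).
\end{equation}
Suppose that $g$ preserves an open annulus $A$ and each of its ends $e,e'$. The coordinates at the ends are $t$ and $t'=c/t$, and $g^*t'-t'=-c(g^*t-t)/(t\,g^*t)$. Therefore
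\begin{equation}\label{annulus}
i_e(g)+i_{e'}(g)=2+N_A(g).
\end{equation}

\emph{Averaging.} Choose a compact strictly analytic domain whose interior meets every orbit. By semistable reduction, it has a finite set of points of type $2$, including its boundary, whose complement is a disjoint union of open discs and finitely many open annuli (see \cite{duc}). The translates of this set form a closed discrete subset of $Y$. Adding finitely many further orbits, we get a $J$-stable vertex set whose complement in $Y$ is a disjoint union of open discs and annuli. The annuli are the edges of a connected locally finite graph. After adding their midpoints, $J$ acts on this graph without inversions. The quotient is a finite connected graph, say with $V$ vertices and $E$ edges.

Integrate (\ref{vertex}) over $J_x$, for the Haar probability measure. The identity has measure zero. The right side becomes $2-\dim H^1(C_x,\Q_\ell)^{J_x}\leq2$. On the left, the finitely many terms coming from annuli are bounded, and the others are nonnegative. So the left side becomes the sum, over the $J_x$-orbits of directions $e$, of the mean of $i_e$ on $J_e$. Now sum over the orbits of vertices and use (\ref{disc}) and (\ref{annulus}). We get
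$$2E+\sum_A\overline{N}_A\leq2V,$$
where $A$ runs over the orbits of discs and annuli, and $\overline N_A$ is the mean of $N_A$ on the stabilizer of $A$.

The poles of $z$ form a discrete $J$-stable set, so each of them is fixed by an open subgroup. If there is a pole, then some $\overline N_A$ is positive, and so $E<V$. The quotient graph is then a tree, and $J$ is generated by the compact groups $J_x$. This forces $|\alpha|=1$, a contradiction.
\end{proof}

\section{The case of a simple group}

In this section $\g$ is simple, and $f:\Sigma\to Z^{\an}$ is as in lemma \ref{reduce}, extended to $C$. The previous results apply with $X=\Sigma$, $G=H$ and $\Lambda=1$. For a torsion free cocompact lattice $\Delta\subset H$ we write $M_\Delta=\Delta\backslash\Sigma$.

The space $\Sigma$ contains no projective curve. Indeed, $\omega_\Sigma$ would have positive degree on such a curve because it comes from $M_\Delta$, and negative degree because it equals $f^*\omega_Z$.

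\begin{prop}\label{avoid}
$f(\Sigma)$ does not meet $Z_P$ for any proper parabolic $\Q_p$-subgroup $P$.
\end{prop}

\begin{proof}
Suppose that it does. By lemma \ref{stab} with $R=P(\Q_p)\cap H$, the components of $f^{-1}(Z_P)$ are compact, so they are finite over $Z_P$. As there are no projective curves, $Z_P$ is a single point $z_0$.

We may assume that $P$ is minimal. Let $P_1\subset P$ be the product of a maximal split torus and the unipotent radical. Then $R=P_1(\Q_p)\cap H$ is cocompact in $H$. Over $C$, the group $P_1$ lies in a Borel subgroup of $P$, which preserves a Schubert curve $S\cong\PR^1$ through $z_0$. Choose a coordinate $z$ on $S$ with its pole at $z_0$. Then $R$ acts on $z$ by affine maps, and $\n_P$ acts by multiples of $\partial/\partial z$.

Let $Y$ be a component of $f^{-1}(S)$ which has a point over $z_0$, and let $J$ be its stabilizer, an open subgroup of $R$. The curve $Y$ is not compact. By lemma \ref{stab}, some $g\in J$ contracts an element $\xi\in\n_P$ which restricts to a nonzero multiple of $\partial/\partial z$. Hence $|\alpha(g)|\neq1$. As $\xi$ lies in the Lie algebra of $J$, the kernel of the action of $J$ on $Y$ is not open. This contradicts proposition \ref{curve}.
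\end{proof}

Let $\B$ be the Bruhat--Tits building of $\bH$ over $\Q_p$. We write $b_i$ for rational Betti numbers.

\begin{lemma}\label{betti}
$b_i(\Delta)\leq b_i(M_\Delta(\CC))$ for all $i$.
\end{lemma}

\begin{proof}
By proposition \ref{avoid} and lemma \ref{generic} with $P=\bH$, the map $f$ is finite \'etale over a neighbourhood of each generic point of $Z$. The set of generic points is connected. Indeed, in the affine coordinates of a big cell they are the multiplicative norms on a polynomial ring, and each is joined to all large Gauss norms by the polydiscs of increasing radius around it. This set meets the open set $f(\Sigma)$. So $f$ has a constant degree $\delta>0$ over it.

By \cite{rtw}, \S2, there is a continuous $H$-equivariant map $\B\to Z^{\an}$. Its values are monomial norms in the coordinates of big cells, so they are generic. Let $\B'$ be the topological fibre product of $\B$ and $\Sigma$ over $Z^{\an}$. The projection $q:\B'\to\B$ is proper with finite fibres. Summing over the fibres, with the local degrees of $f$ as weights, gives an equivariant map of sheaves $q_*\Q\to\Q$ which is multiplication by $\delta$ on $\Q$. Hence
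$$H^i(\Delta,\Q)=H^i(\Delta\backslash\B,\Q)\to H^i(\Delta\backslash\B',\Q)$$
is injective. This map factors through the cohomology of the topological space $|M_\Delta^{\an}|$. By \cite{ber2}, for a variety defined over a local field and $\ell\neq p$, the map $H^i(|M_\Delta^{\an}|,\Q_\ell)\to H^i_{\text{\'et}}(M_\Delta,\Q_\ell)$ is injective. The target has dimension $b_i(M_\Delta(\CC))$.
\end{proof}

Now choose $\Delta$ with dense commensurator in $H$. Choose a decreasing sequence of normal subgroups $\Delta_j$ of finite index, cofinal among all subgroups of finite index. The use of Hecke correspondences in the next proof goes back to Kazhdan's work on conjugates of arithmetic varieties, see \cite{mil}.

\begin{lemma}\label{tower}
The universal covering $W$ of $M_\Delta(\CC)$ is a bounded symmetric domain, and the group $\Pi=\bigcap_j\pi_1(M_{\Delta_j}(\CC))$ is trivial.
\end{lemma}

\begin{proof}
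The group $\Aut(W)$ preserves the K\"ahler--Einstein metric, so it is a real Lie group acting properly. Let $N$ be the normalizer of $\Pi$ in it. This is a closed subgroup containing $\pi_1(M_\Delta(\CC))$. An element of the commensurator of $\Delta$ induces an isomorphism between two finite coverings of $M_\Delta$, compatible with the towers above them. So its lifts to $W$ lie in $N$.

By the theorem of Nadel and Frankel quoted in the introduction, $W=D\times W'$, where $D$ is a bounded symmetric domain and $\Aut(W)^0=\Aut(D)^0$. Moreover the fundamental group meets $\Aut(D)^0$ in a lattice. This lattice normalizes $N^0$. By Borel's density theorem, $N^0=\Aut(D_1)^0$ for a factor $D_1$ of $D$. Write $W=D_1\times W_1$. The discrete group $N/N^0$ acts properly on $W_1$. The quotient is a compact complex space onto which $M_\Delta(\CC)$ maps, so it is Moishezon.

If $W_1$ is not a point, we obtain a nonconstant rational function on $M_\Delta$ whose pullback to $\Sigma$ is invariant under the commensurator. By density it is invariant under $H$, and so it is killed by $\g$. This is impossible, since $\g$ spans $T_\Sigma$. Hence $W=D_1$. The connected group $N^0=\Aut(W)^0$ centralizes the discrete group $\Pi$. Its centralizer in $\Aut(W)$ is trivial, so $\Pi=1$.
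\end{proof}

\begin{prop}\label{simple}
There are $d\geq1$ and a finite extension $k\subset C$ of $\Q_p$ such that $H=PSL_{d+1}(k)$, $Z=\PR^d$ with the standard action, and $f(\Sigma)\subset\Omega^d_k$.
\end{prop}

\begin{proof}
The Euler characteristic of $\Delta$ is nonzero (\cite{ser}, \S3). So for some $i\leq\dim\B$, the ratio $b_i(\Delta_j)/[\Delta:\Delta_j]$ does not tend to $0$. By lemma \ref{betti}, neither does $b_i(M_{\Delta_j}(\CC))/[\Delta:\Delta_j]$. By lemma \ref{tower} and L\"uck's approximation theorem \cite{luc}, the latter ratio tends to the $i$-th $L^2$-Betti number of $M_\Delta(\CC)$. For a compact quotient of a bounded symmetric domain, this number vanishes unless $i$ is the complex dimension \cite{gro}. Therefore
$$\dim Z=i\leq\dim\B.$$

The group $\bH$ is the restriction of scalars of an absolutely simple adjoint group over a finite extension $k$ of $\Q_p$. Let $d$ be the absolute rank of that group. Its $k$-rank is $\dim\B\leq d$. The variety $Z$ is a product of nontrivial flag varieties of this group, indexed by some of the embeddings $k\to C$.

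Each factor has dimension at least $d$. To see this, fix a simple root in the unipotent radical defining the factor. The sums along the $d$ paths in the Dynkin diagram which start at this root are roots of the unipotent radical. If there are no others, the highest root is one of them, and the factor is $\PR^d$ in type $A_d$.

Hence there is just one factor, and the group is split of type $A_d$. We use the corresponding embedding of $k$ in $C$. After applying the outer automorphism if necessary, the action on $Z=\PR^d$ is the standard one. A $k$-rational hyperplane is the closed orbit $Z_P$ of its stabilizer $P$, so proposition \ref{avoid} gives the last assertion.
\end{proof}

\section{Proof of the main theorem}

The first statement of theorem \ref{T} is proposition \ref{lc}. Apply proposition \ref{simple} to the spaces provided by lemma \ref{reduce} for the factors $H_i$. We get $H_i=PSL_{d_i+1}(k_i)$ and, after enlarging $K$, $Z_i=\PR^{d_i}_K$. Together with lemma \ref{image}, this proves (1).

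The same two results show that $f(x)\in\prod_i\Omega^{d_i}_{k_i}$ for every $x\in X(\bar K)$. The preimage in $X$ of a $k_i$-rational hyperplane of $Z_i$ is thus a closed analytic subspace without rigid points, and so it is empty. Hence $f$ maps $X$ to $\prod_i\Omega^{d_i}_{k_i}$.

The group $H$ acts cocompactly on $\Lambda\backslash X$ and properly on $\prod_i\Omega^{d_i}_{k_i}$. So under the equivariant map between these spaces, preimages of compact sets are compact. As $\Lambda\backslash X$ has no boundary, this map is proper. Its image is closed, and it is open because $f$ is smooth. The target is connected, so $f$ is surjective. This proves (2). Statement (3) is proposition \ref{split}. \qed

\section{Corollaries of theorem \ref{T}}

The first corollary has the form of Kazhdan's conjecture. Drinfeld's coverings \cite{dri} show that finite \'etale coverings must be allowed in its conclusion.

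\begin{theorem}\label{S}
Let $G$ be as in theorem \ref{T}. Suppose that $\g$ spans the tangent space of $X$ at some point. Then, after a finite extension of $K$, $\Lambda\backslash X$ is a finite \'etale covering of a product of Drinfeld spaces. The supposition holds if $[G:\Gamma]=\infty$ and no finite \'etale covering of $M_C$ is a product of two varieties of positive dimension.
\end{theorem}

\begin{proof}
If $\g$ spans a tangent space, then $\cK=0$ and $f$ is \'etale. So $\Lambda$ acts freely on geometric points, and the proper morphism from $\Lambda\backslash X$ is \'etale, hence finite. If $[G:\Gamma]=\infty$, then $G$ is not discrete, because $G/\Gamma$ is compact. Then $\dim M_1>0$, and under the last hypothesis $M_2$ is a point.
\end{proof}

\begin{proof}[Proof of theorem \ref{R}]
Let $G$ be the closure of the commensurator. By the theorem of Nadel and Frankel, the universal covering of $M(\CC)$ is $W=D\times W'$, where $D$ is a bounded symmetric domain and $\Aut(W)^0=\Aut(D)^0$. Let $\fk$ be the complex span of the holomorphic vector fields generating this group. It is a semisimple Lie algebra, and its elements are determined by their $2$-jets at any point. Their $3$-jets span a subbundle $\mathcal E$ of the jet bundle $J^3T_M$, which is algebraic. The formal vector fields at a point whose $3$-jets lie in $\mathcal E$ are exactly the elements of $\fk$. Indeed, if $j^3\xi=\sum\phi_i\,j^3\xi_i$ for a basis $(\xi_i)$ of $\fk$, then $\sum d\phi_i\otimes j^2\xi_i=0$, so the $\phi_i$ are constant.

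The quotient $\Aut(W)\backslash W$ is a Moishezon space of dimension $\dim W'$. Its meromorphic functions give a field $\mathcal R$ of rational functions on $M_C$. The common kernel of their differentials is generically $T_D$.

An element of the commensurator induces an isomorphism between two finite \'etale coverings of $M$, which lifts to $W$. So it preserves the pullback of $\mathcal E$ to $X_C$, and it fixes the functions in $\mathcal R$. By continuity, so does every element of $G$.

Let $U$ and $A$ be as in lemma \ref{lie}, with $\operatorname{Spf}A$ connected. Let $g\in G\cap U$ and $\eta=\log g^*$. The flow of $\eta$ is analytic in time, and at integer times it is a power of $g$. Hence $\eta$ kills $\mathcal R$ and preserves $\mathcal E$. So the formal germ of $\eta$ at a fixed $C$-point is tangent to $D$ and normalizes $\fk$. Every derivation of $\fk$ is inner, so $\eta-\xi$ commutes with $\fk$ for some $\xi\in\fk$. In Harish-Chandra coordinates on $D$, the algebra $\fk$ contains the constant vector fields and the Euler field. A formal vector field tangent to $D$ which commutes with these is zero. Thus $\eta\in\fk$.

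The derivations of $A[1/p]$ whose germ lies in $\fk$ form a Lie algebra of finite dimension over $K$. Here we may first enlarge $K$ and choose $\operatorname{Spf}A$ geometrically connected, so that derivations which are independent over $K$ have germs which are independent over $C$. By lemma \ref{lie}, $G$ is a $p$-adic Lie group. If $\Gamma$ has infinite index in its commensurator, then $G$ is not discrete, since $G/\Gamma$ is compact. So $r\geq1$ in theorem \ref{T}.
\end{proof}

\fussy

\begin{thebibliography}{RTW}
\bibitem[Alo]{alon} Alon, G., Automorphisms of products of Drinfeld half planes, arXiv, March 2017.

\bibitem[Ard]{ard} Ardakov, K., Equivariant $\mathcal D$-modules on rigid analytic spaces, Ast\'erisque {\bf 423} (2021).

\bibitem[AB]{ab} Atiyah, M. F., Bott, R., The Yang--Mills equations over Riemann surfaces, Philos. Trans. Roy. Soc. London A {\bf 308} (1983), 523--615.

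\bibitem[Bea]{bea} Beauville, A., Complex manifolds with split tangent bundle, in: Complex analysis and algebraic geometry, de Gruyter, 2000, 61--70.

\bibitem[Ber1]{ber1} Berkovich, V. G., The automorphism group of the Drinfeld half-plane, C. R. Acad. Sci. Paris S\'er. I {\bf 321} (1995), 1127--1132.

\bibitem[Ber2]{ber2} Berkovich, V. G., An analog of Tate's conjecture over local and finitely generated fields, Int. Math. Res. Not. (2000), no. 13, 665--680.

\bibitem[BH]{bh} Borel, A., Harder, G., Existence of discrete cocompact subgroups of reductive groups over local fields, J. Reine Angew. Math. {\bf 298} (1978), 53--64.

\bibitem[Cor]{cor} Corlette, K., Flat $G$-bundles with canonical metrics, J. Diff. Geom. {\bf 28} (1988), 361--382.

\bibitem[Dem]{dem} Demailly, J.-P., On the Frobenius integrability of certain holomorphic $p$-forms, in: Complex geometry (G\"ottingen, 2000), Springer, 2002, 93--98.

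\bibitem[Dri]{dri} Drinfeld, V. G., Coverings of $p$-adic symmetric regions, Funct. Anal. Appl. {\bf 10} (1976), 107--115.

\bibitem[Duc]{duc} Ducros, A., La structure des courbes analytiques, manuscript.

\bibitem[Fra]{fra} Frankel, S., Locally symmetric and rigid factors for complex manifolds via harmonic maps, Ann. of Math. {\bf 141} (1995), 285--300.

\bibitem[Gro]{gro} Gromov, M., K\"ahler hyperbolicity and $L_2$-Hodge theory, J. Diff. Geom. {\bf 33} (1991), 263--292.

\bibitem[GS]{gs} Guillemin, V., Sternberg, S., Remarks on a paper of Hermann, Trans. Amer. Math. Soc. {\bf 130} (1968), 110--116.

\bibitem[Har]{har} Hartshorne, R., Ample vector bundles on curves, Nagoya Math. J. {\bf 43} (1971), 73--89.

\bibitem[Hub]{hub} Huber, R., Swan representations associated with rigid analytic curves, J. Reine Angew. Math. {\bf 537} (2001), 165--234.

\bibitem[IK]{ik} Ishida, M.-N., Kato, F., The strong rigidity theorem for non-Archimedean uniformization, T\^ohoku Math. J. {\bf 50} (1998), 537--555.

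\bibitem[KP]{kp} Kov\'acs, S., Patakfalvi, Zs., Projectivity of the moduli space of stable log-varieties and subadditivity of log-Kodaira dimension, J. Amer. Math. Soc. {\bf 30} (2017), 959--1021.

\bibitem[KR]{kr} Kudla, S., Rapoport, M., New cases of $p$-adic uniformization, Ast\'erisque {\bf 370} (2015), 207--241.

\bibitem[L\"uc]{luc} L\"uck, W., Approximating $L^2$-invariants by their finite-dimensional analogues, Geom. Funct. Anal. {\bf 4} (1994), 455--481.

\bibitem[MR]{mr} Mehta, V. B., Ramanathan, A., Semistable sheaves on projective varieties and their restriction to curves, Math. Ann. {\bf 258} (1982), 213--224.

\bibitem[Mil]{mil} Milne, J. S., Kazhdan's theorem on arithmetic varieties, arXiv:math/0106197.

\bibitem[Nad]{nad} Nadel, A. M., Semisimplicity of the group of biholomorphisms of the universal covering of a compact complex manifold with ample canonical bundle, Ann. of Math. {\bf 132} (1990), 193--211.

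\bibitem[Par]{par} Parreau, A., Sous-groupes elliptiques de groupes lin\'eaires sur un corps valu\'e, J. Lie Theory {\bf 13} (2003), 271--278.

\bibitem[Poo]{poo} Poonen, B., $p$-adic interpolation of iterates, Bull. London Math. Soc. {\bf 46} (2014), 525--527.

\bibitem[Pra]{pra} Prasad, G., Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits, Bull. Soc. Math. France {\bf 110} (1982), 197--202.

\bibitem[PV]{pv} van der Put, M., Voskuil, H., Symmetric spaces associated to split algebraic groups over a local field, J. Reine Angew. Math. {\bf 433} (1992), 69--100.

\bibitem[RZ]{rz} Rapoport, M., Zink, Th., Period spaces for $p$-divisible groups, Ann. of Math. Stud. {\bf 141}, Princeton Univ. Press, 1996.

\bibitem[RTW]{rtw} R\'emy, B., Thuillier, A., Werner, A., Bruhat--Tits theory from Berkovich's point of view. I, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 43} (2010), 461--554.

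\bibitem[Ser]{ser} Serre, J.-P., Cohomologie des groupes discrets, in: Prospects in mathematics, Ann. of Math. Stud. {\bf 70}, 1971, 77--169.

\bibitem[Var]{var} Varshavsky, Y., $p$-adic uniformization of unitary Shimura varieties. II, J. Diff. Geom. {\bf 49} (1998), 75--113.
\end{thebibliography}
\end{document}
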